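\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\OO{\mathcal{O}}
\newcommand\Nm{\mathrm{N}}
\newcommand\Cl{\mathrm{Cl}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fp{\mathfrak{p}}
\newcommand\Ot{\widetilde{O}}

\begin{document}

\title[Deterministic computation of quadratic class numbers]{Deterministic computation of quadratic class numbers without the Riemann hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1971, Shanks published a method which is expected to find the class number of an imaginary quadratic field of discriminant $D$ in about $|D|^{1/4}$ steps. The known analyses of its deterministic versions use the generalized Riemann hypothesis. In this paper, we give a deterministic algorithm that computes this class number in time $O(|D|^{1/4+\varepsilon})$, and we prove both its correctness and its running time unconditionally. To our knowledge, the best previous bound of this kind was $O(|D|^{1/2+\varepsilon})$. For real quadratic fields we obtain $O(D^{4/11+\varepsilon})$. As an application, the Hurwitz class number $H(n)$ and the number of representations of $n$ as a sum of three squares can be computed in time $O(n^{1/4+\varepsilon})$.
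\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and main results}
The class group $\Cl$ of a quadratic field $K$ of discriminant $D$ is the group of its fractional ideals modulo the principal ones. Its order $h=h(D)$ is the class number. Put $q=|D|$, and let $\chi$ be the Kronecker symbol attached to $D$. Dirichlet's class number formula reads
\begin{align}
h&=\frac{\sqrt q}{\pi}L(1,\chi)\qquad(D<-4),\label{eq:cnfI}\\
hR&=\frac{\sqrt q}{2}L(1,\chi)\qquad(D>0),\label{eq:cnfR}
\end{align}
where $R$ is the regulator. Combined with the functional equation of $L(s,\chi)$, these formulas give $h$ in time $O(q^{1/2+\varepsilon})$; see \cite[Chapter 5]{Co-93}.

In 1971, Shanks \cite{Sh-71} introduced the baby-step giant-step method for $D<0$. One estimates $h$ by a truncated Euler product, and then corrects the estimate by computing with the classes of small prime ideals. In practice this takes about $q^{1/4}$ steps or fewer. His discovery of the infrastructure \cite{Sh-72} made similar computations possible for $D>0$. To turn the method into a theorem, one must know that the estimate is accurate and that the ideals in use generate enough of $\Cl$. In 1982, Lenstra \cite{Le-82} and Schoof \cite{Sc-82} did this under the generalized Riemann hypothesis (GRH), and obtained the running time $O(q^{1/5+\varepsilon})$.

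Randomized methods were studied later. Hafner and McCurley \cite{HM-89} gave a subexponential algorithm for $D<0$ under GRH, and Buchmann \cite{Bu-90} extended their method to other fields. Srinivasan \cite{Sr-98} estimated $L(1,\chi)$ by random sampling, which for $D>0$ gives a probabilistic algorithm with expected time $O(q^{1/5+\varepsilon})$ without GRH.

The work closest to ours is due to Booker \cite{Bo-06}. In 2006, he observed that Burgess's bound for character sums determines $h$ in time $O(q^{1/4+\varepsilon})$ once a subgroup of $\Cl$ of small index is known. The output of his algorithm is unconditionally correct. Its running time is $O(q^{1/4+\varepsilon})$ under GRH, which is needed to guarantee that the subgroup is found. As far as we know, $O(q^{1/2+\varepsilon})$ has remained the best running time proved for a deterministic algorithm with no hypothesis, for either sign of $D$.

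In this paper, we lower the exponent $1/2$ for both signs. We prove (see Theorems \ref{mainI} and \ref{mainR} below) that, for every $\varepsilon>0$, the class number can be computed deterministically and unconditionally in time
\[
O_\varepsilon\big(|D|^{1/4+\varepsilon}\big)\quad\text{if }D<0,
\qquad
O_\varepsilon\big(D^{4/11+\varepsilon}\big)\quad\text{if }D>0.
\]
Thus Shanks's exponent holds for every imaginary quadratic field without GRH. For real fields we reach the exponent $1/4$ only with random choices, which affect the running time but never the output.

The algorithms compute the order of $\Cl$ and do not determine its structure. The constants in the running times depend on Siegel's theorem and are ineffective, but the correctness of the output does not depend on that theorem; see Remark \ref{rem:effective}.

\subsection{Ideals of small norm}
Without GRH, no split prime is known to exist below roughly $q^{1/4}$. Vinogradov and Linnik \cite{VL-66} reached this bound by combining the theorems of Burgess and Siegel; see also Pollack \cite{Po-17}. We are therefore forced to work with about $q^{1/4}$ ideals. They are not known to generate $\Cl$. They are also so numerous that, within the time allowed, we cannot run a baby-step giant-step search for each of them. The following results deal with these difficulties.
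\begin{itemize}
\item The ideals of norm at most $q^{1/4+\eta}$ generate a subgroup of index $q^{O(\eta)}$. See Lemma \ref{lem:many} and Proposition \ref{prop:large}.
\item Given $N$ generators of a finite abelian group $G$ and bounds $M\le|G|\le U$, a divisor $d\ge M$ of $|G|$ can be found in about $N+\sqrt U$ steps. At most one Sylow subgroup is too large to list, and the lower bound $M$ makes it unnecessary to compute that one. See Proposition \ref{prop:divisor}.
\item For $D>0$, any list of slightly more than $(|G|R)^{1/2}$ of our ideals contains one whose class is outside a given subgroup $G$, and the whole list can be tested in about $(|G|R)^{3/4}$ steps. See Proposition \ref{prop:large} and Lemma \ref{lem:search}.
\end{itemize}

Lemma \ref{lem:many} follows the argument of Vinogradov and Linnik. The principle that ideals of small norm rarely share a class is classical; Ellenberg and Venkatesh \cite{EV-07} use it to bound torsion in class groups. Computing the exponent of a group first and its Sylow subgroups afterwards is also a standard procedure; see Sutherland \cite{Su-07}. Our last step, in which a divisor of $h$ is combined with a short character sum, is Booker's.

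\subsection{Organization and notation}
Section \ref{sec:ideals} contains the analytic estimates and the lower bound for subgroups generated by small ideals. In Section \ref{sec:class} we describe the computations in the class group and prove the main theorems. Section \ref{sec:examples} gives an example and some applications.

Throughout, $D$ is a fundamental discriminant with $q>8$, and $\OO$ is the ring of integers of $K$. We write $\Nm$ for the norm, $[\fa]$ for the class of $\fa$, and $\tau$ for the divisor function. An integral ideal is \emph{primitive} if no rational integer greater than $1$ divides it. We put $\rho=1$ if $D<0$. If $D>0$, then $\rho$ is any fixed integer with $R\le\rho\le R+2$. Since $R\ge\log\frac{1+\sqrt5}{2}$, we have $\rho\le6R$ in that case. The elementary bound $L(1,\chi)\le\log q+2$ gives, for both signs of $D$,
\begin{equation}\label{eq:U}
\rho h\le 3\sqrt q\,(\log q+2).
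\end{equation}

Time is measured in bit operations on a random access machine, and tables are stored as balanced search trees. We write $\Ot(Y)$ for $O(Y(\log q)^{c})$ with a constant $c$. Implied constants, and the meaning of ``$q$ is large'', may depend on the fixed parameters $r$, $\eta$ and $\varepsilon$. Arithmetic with ideals, and the composition and reduction of binary quadratic forms, take polynomial time \cite{BV-07,Co-93}.

\section{Character sums and small ideals}\label{sec:ideals}

\subsection{Approximation of $L(1,\chi)$}
We recall Burgess's theorem \cite{Bu-63}. If $\psi$ is a nonprincipal character to a cubefree modulus $k$, then for every integer $r\ge1$, every $\delta>0$ and every interval $I$ of $Y$ consecutive integers,
\begin{equation}\label{eq:burgess}
\sum_{n\in I}\psi(n)\ll_{r,\delta}Y^{1-1/r}k^{(r+1)/(4r^2)+\delta}.
\end{equation}
The implied constant is effective. Set $S(x)=\sum_{n\le x}\chi(n)$.

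\begin{lemma}\label{lem:burgess}
Let $r\ge2$ be an integer and $Q=q^{1/4+1/(2r)}$. For $x\ge1$ we have, with effective constants,
\begin{align}
S(x)&\ll x(Q/x)^{1/r},\label{eq:S}\\
L(1,\chi)&=\sum_{n\le x}\frac{\chi(n)}{n}+O\big((Q/x)^{1/r}\big).\label{eq:LB}
\end{align}
\end{lemma}

\begin{proof}
Write $\chi=\chi_1\psi$, where the modulus of $\chi_1$ divides $8$ and $\psi$ is primitive modulo the odd part $k$ of $q$. The number $k$ is squarefree, and $k>1$ because $q>8$. If $8\bar 8\equiv1\pmod k$, then
\[
\chi(8j+a)=\chi_1(a)\psi(8)\psi(j+\bar8a).
\]
Hence $|S(x)|$ is bounded by the absolute values of eight sums of $\psi$ over intervals of length $O(x)$. Now \eqref{eq:burgess} with $\delta=1/(4r^2)$ gives \eqref{eq:S}. For \eqref{eq:LB}, insert \eqref{eq:S} into
\[
\sum_{n>x}\frac{\chi(n)}n=-\frac{S(x)}x+\int_x^\infty\frac{S(t)}{t^2}\,dt.\qedhere
\]
\end{proof}

For real fields we also use the Weyl bound
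\begin{equation}\label{eq:weyl}
L(\tfrac12+it,\chi)\ll_\delta\big(q(1+|t|)\big)^{1/6+\delta}\qquad(\delta>0).
\end{equation}
The exponent $1/6$ in $q$ goes back to Conrey and Iwaniec \cite{CI-00}. In the form \eqref{eq:weyl}, the bound was proved for all primitive characters by Petrow and Young \cite{PY-23}.

\begin{lemma}\label{lem:weyl}
For $x\ge1$ and $\delta>0$,
\[
L(1,\chi)=\sum_{n\le x}\frac{\chi(n)}n\Big(1-\frac nx\Big)+O_\delta\big(x^{-1/2}q^{1/6+\delta}\big).
\]
\end{lemma}

\begin{proof}
We may assume $\delta<1/2$. The sum equals
\[
\frac1{2\pi i}\int_{\mathrm{Re}\,s=1}L(1+s,\chi)\frac{x^s}{s(s+1)}\,ds.
\]
Move the line to $\mathrm{Re}\,s=-1/2$. The pole at $s=0$ contributes $L(1,\chi)$, and \eqref{eq:weyl} bounds the remaining integral.
\end{proof}

\subsection{The ideals $\fa_n$}
Fix a rational number $0<\eta<1/4$ and set
\[
B=q^{1/4+\eta}.
\]
For each prime $p$ that splits in $K$, choose one of the two prime ideals above it. To be definite, take $\fp_p=p\Z+\frac{b+\sqrt D}{2}\Z$, where $b$ is the least nonnegative solution of $b^2\equiv D\pmod{4p}$. If all prime factors of $n=\prod p^{e_p}$ split, define
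\[
\fa_n=\prod_p\fp_p^{e_p}.
\]
Then $\Nm\fa_n=n$ and $\fa_m\fa_n=\fa_{mn}$. Every $\fa_n$ is primitive, since the conjugate of $\fp_p$ never occurs in it. Let $\mathcal S$ be the set of positive integers $n\le B$ all of whose prime factors split.

\begin{lemma}\label{lem:many}
Put $r=\lceil2/\eta\rceil$ and $\delta=\eta/(4r)$. If $q$ is large and $L(1,\chi)\ge q^{-\delta/2}$, then
\begin{equation}\label{eq:many}
|\mathcal S|\ge q^{1/4}.
\end{equation}
In particular, \eqref{eq:many} holds for all but finitely many $D$.
\end{lemma}

\begin{proof}
Let $A$ be the number of integral ideals of norm at most $B$, and let $y=q^{1/4+\eta/2}$. Since $\zeta_K(s)=\zeta(s)L(s,\chi)$,
\[
A=\sum_{n\le y}\chi(n)\Big\lfloor\frac Bn\Big\rfloor+\sum_{m\le B/y}\big(S(B/m)-S(y)\big).
\]
We apply Lemma \ref{lem:burgess}. The first sum is $BL(1,\chi)+O(y+B(Q/y)^{1/r})$. The second is $O(B(Q/y)^{1/r})$, because $\sum_{m\le B/y}m^{1/r-1}\le r(B/y)^{1/r}$. Our choice of $r$ gives $Q/y\le q^{-\eta/4}$. Hence
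\begin{equation}\label{eq:A}
A=B\big(L(1,\chi)+O(q^{-\delta})\big)\ge Bq^{-\delta}
\end{equation}
for large $q$.

The norm $\nu$ of an ideal counted by $A$ can be written as $\nu=nmk^2$ with $n\in\mathcal S$ and $m\mid q$. Each $\nu$ is the norm of at most $\tau(\nu)\ll q^\delta$ ideals. There are $O(Bq^{-3\delta})$ values of $\nu$ with $k>q^{3\delta}$, and at most $|\mathcal S|\tau(q)q^{3\delta}$ with $k\le q^{3\delta}$. Therefore
\[
A\ll Bq^{-2\delta}+|\mathcal S|q^{5\delta}.
\]
Comparing with \eqref{eq:A} gives $|\mathcal S|\gg Bq^{-6\delta}$. Since $6\delta<\eta/2$, this proves \eqref{eq:many}. The last assertion follows from Siegel's theorem \cite{Si-35}, which states that $L(1,\chi)\gg_\kappa q^{-\kappa}$ for every $\kappa>0$.
\end{proof}

Writing down $\fp_p$ requires a square root modulo $p$. No deterministic polynomial time algorithm is known for that problem, but we only need its cost on average.

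\begin{lemma}\label{lem:list}
The set $\mathcal S$ and the ideals $\fa_n$, $n\in\mathcal S$, can be computed deterministically in time $\Ot(B)$.
\end{lemma}

\begin{proof}
A sieve factors all integers up to $B$, and the values $\chi(p)$ then determine $\mathcal S$. For each odd split prime $p\le B$, find the least quadratic nonresidue $z_p$ modulo $p$ by trial. Given $z_p$, the Tonelli--Shanks algorithm \cite[Section 1.5]{Co-93} finds a square root of $D$ modulo $p$, and hence $\fp_p$, in deterministic polynomial time. Erd\H os \cite{Er-61} proved that $\sum_{2<p\le B}z_p\ll B/\log B$, so all the trials together take time $\Ot(B)$. Finally, each $\fa_n$ is a product of $O(\log q)$ of the ideals $\fp_p$.
\end{proof}

\subsection{Subgroups containing many classes $[\fa_n]$}

For $D>0$ we regard $K$ as a subfield of $\R$, write $\alpha'$ for the conjugate of $\alpha$, and put
\[
\ell(\alpha)=\tfrac12\log|\alpha/\alpha'|\qquad(\alpha\in K^\times).
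\]
This is a homomorphism, and it maps $\OO^\times$ onto $R\Z$.

\begin{lemma}\label{lem:perclass}
Let $X\ge\sqrt q$. Every ideal class contains at most $11\rho X/\sqrt q$ primitive ideals of norm at most $X$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be a plane lattice of covolume $\Delta$, and let $\Omega$ be a compact convex set symmetric about $0$. We claim that $\Omega$ contains at most
\begin{equation}\label{eq:convex}
\max\{1,\mathrm{area}(\Omega)/\Delta\}
\end{equation}
pairs $\pm\alpha$ of primitive vectors of $\Lambda$. Indeed, suppose there are $k\ge2$ pairs. The $2k$ vectors have distinct directions. Joining angularly consecutive ones gives $2k$ nondegenerate lattice triangles with a vertex at $0$. They lie in $\Omega$, have disjoint interiors, and each has area at least $\Delta/2$. This proves the claim.

Fix an ideal $\fb$ in the inverse of the given class. Each ideal to be counted has the form $\alpha\fb^{-1}$, where $\alpha\in\fb$ and $|\Nm\alpha|\le X\Nm\fb$. As the ideal is primitive, $\alpha$ is a primitive vector of the lattice $\fb$.

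If $D<0$, then $\fb\subset\C$ has covolume $\Nm\fb\sqrt q/2$, and $\alpha$ lies in a disc of area $\pi X\Nm\fb$. By \eqref{eq:convex} there are at most $2\pi X/\sqrt q$ ideals.

If $D>0$, embed $\fb$ in $\R^2$ by $\alpha\mapsto(\alpha,\alpha')$. The covolume is $\Nm\fb\sqrt q$. After multiplying $\alpha$ by a unit, we have $j\le\ell(\alpha)<j+1$ for an integer $0\le j<\rho$. Then
\[
|\alpha|\le e^{j+1}(X\Nm\fb)^{1/2},\qquad|\alpha'|\le e^{-j}(X\Nm\fb)^{1/2}.
\]
For each $j$ this is a rectangle of area $4eX\Nm\fb$. By \eqref{eq:convex} there are at most $4e\rho X/\sqrt q$ ideals. Both $2\pi$ and $4e$ are less than $11$.
\end{proof}

\begin{prop}\label{prop:large}
Let $\mathcal A\subseteq\mathcal S$, and let $G$ be a subgroup of $\Cl$ that contains $[\fa_n]$ for every $n\in\mathcal A$. If $q$ exceeds an effective bound depending only on $\eta$, then
\[
\rho|G|\ge|\mathcal A|^2q^{-3\eta}.
\]
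\end{prop}

\begin{proof}
Let $\tau^*=\max_{\nu\le B^2}\tau(\nu)$. The products $mn$ with $m,n\in\mathcal A$ take at least $|\mathcal A|^2/\tau^*$ values. The corresponding ideals $\fa_{mn}$ are distinct and primitive, have norm at most $B^2=q^{1/2+2\eta}$, and have their classes in $G$. By Lemma \ref{lem:perclass},
\[
|\mathcal A|^2/\tau^*\le11\rho q^{2\eta}|G|.
\]
The divisor bound gives $11\tau^*\le q^\eta$ for large $q$.
\end{proof}

\section{Class numbers}\label{sec:class}

\subsection{A large divisor of the order of a group}
In the next proposition the elements of the group are assumed to have unique representatives, so that they can be stored and looked up in a table. This holds for $\Cl$ when $D<0$, where each class corresponds to exactly one reduced form. A \emph{step} is a group operation, a table operation, or an arithmetic operation on integers of $O(\log 2U)$ bits.

\begin{prop}\label{prop:divisor}
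Suppose we are given generators $g_1,\dots,g_N$ of a finite abelian group $G$ and integers $M$, $U$ with $1\le M\le|G|\le U$. Then one can deterministically find an integer $d$ such that
\[
d\text{ divides }|G|\qquad\text{and}\qquad d\ge M
\]
in $O\big((N+\sqrt U)(\log 2U)^2\big)$ steps.
\end{prop}

\begin{proof}
We first compute the exponent $E$ of $G$. Start with $E=1$ and compute $g_i^E$ for $i=1,\dots,N$ in turn. Whenever $g_i^E\ne1$, find the order of $g_i^E$ by the baby-step giant-step method in $O(\sqrt U)$ steps, and multiply $E$ by that order. This replaces $E$ by the least common multiple of $E$ and the order of $g_i$. Each replacement at least doubles $E$, and always $E\le U$. Thus there are at most $\log_2U$ searches, however large $N$ is. We factor the final $E$ by trial division in $O(\sqrt U)$ steps.

Let $p$ be a prime factor of $E$, and write $E=p^eE'$ with $p\nmid E'$. The Sylow $p$-subgroup $G_p$ is generated by the elements $x_i=g_i^{E'}$. We try to list it, starting from the subgroup $L=\{1\}$. If $x_i\in L$, we pass to the next generator. Otherwise we adjoin the cosets $x_iL,\dots,x_i^{k-1}L$, where $k$ is the first positive integer with $x_i^k\in L$. We abandon the attempt as soon as more than $\sqrt U$ elements have been listed. Each new element costs $O(1)$ steps, so the attempt costs $O(N\log 2U+\sqrt U)$ steps. It either determines $|G_p|$ or shows that $|G_p|>\sqrt U$. There are at most $\log_2U$ primes $p$.

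If no attempt is abandoned, return $d=\prod_p|G_p|=|G|$. Otherwise, since $|G|\le U$, exactly one attempt is abandoned, say that for $p_0$. We then know $m=\prod_{p\ne p_0}|G_p|$, and $|G|=mp_0^{v}$ for some unknown $v$. Let $u\ge0$ be the least integer with $mp_0^u\ge M$, and return $d=mp_0^u$. The inequality $|G|\ge M$ forces $v\ge u$, so $d$ divides $|G|$.
\end{proof}

\subsection{Searching in the class group of a real field}
Throughout this subsection $D>0$. The baby-step giant-step method in the infrastructure computes $R$ deterministically and unconditionally in time $O_\delta(R^{1/2}q^\delta)$ for every $\delta>0$, with absolute error at most $q^{-2}$; see \cite{BW-88} and \cite[Chapter 10]{BV-07}. By \eqref{eq:U} this time is $O_\delta(q^{1/4+2\delta})$. We therefore regard this approximation, and $\rho$, as known.

Classes no longer have easily computed unique representatives. We use instead the group introduced by Lenstra \cite{Le-82}; see also Schoof \cite{Sc-08}. The two lemmas below are variants of standard computations in that group, and we prove them in the form that we need.

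Consider pairs $(\fa,t)$, where $\fa$ is a fractional ideal and $t\in\R$, with the product $(\fa,t)(\fb,u)=(\fa\fb,t+u)$. Write
\[
(\fa,t)\sim(\beta\fa,t+\ell(\beta))\qquad(\beta\in K^\times).
\]
This equivalence respects products, and $(\fa,t)\sim(\fa,t+R)$. For $\alpha\in K^\times$ define
\begin{equation}\label{eq:norm}
\|\alpha\|_t^2=e^{-2t}\alpha^2+e^{2t}\alpha'^2=2|\Nm\alpha|\cosh\big(2t-2\ell(\alpha)\big).
\end{equation}
A \emph{label} of $(\fa,t)$ is an ideal $\alpha^{-1}\fa$, where $\alpha$ is a shortest nonzero vector of $\fa$ for $\|\cdot\|_t$. Since $\|\beta\alpha\|_{t+\ell(\beta)}=|\Nm\beta|^{1/2}\|\alpha\|_t$, equivalent pairs have the same labels.

\begin{lemma}\label{lem:labels}
Let $\xi=(\fa,t)$ be given as a product of $O(\log q)$ integral powers of $(\OO,1)$ and of pairs $(\fa_n,0)$ with $n\in\mathcal S$, the exponents being $O(q)$. In time $\Ot(1)$ one can compute a set $\Phi(\xi)$ of $O(1)$ ideals in the class of $\fa$ which contains every label of $(\fa,t+\theta)$ for all $|\theta|\le1$.
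\end{lemma}

\begin{proof}
Consider a pair $(\fb,u)$ that is written with $O(\log q)$ bits and has $u=O(\log q)$. The lattice $\fb$ has covolume $\Nm\fb\sqrt q$ for $\|\cdot\|_u$. Gauss reduction, applied to a rational approximation of this norm, finds a nonzero $\alpha\in\fb$ with $\|\alpha\|_u^2\ll\Nm\fb\sqrt q$ in time $\Ot(1)$. Replace $(\fb,u)$ by the equivalent pair $(\alpha^{-1}\fb,u-\ell(\alpha))$. By \eqref{eq:norm} and $|\Nm\alpha|\ge\Nm\fb$, the integral ideal $\alpha\fb^{-1}$ has norm $O(\sqrt q)$, and $u-\ell(\alpha)=O(\log q)$. The constants in these two bounds are absolute.

Evaluate $\xi$ by repeated squaring, making this replacement after each operation. The ideals are kept exactly, in Hermite normal form, and the second coordinates are rounded. There are $O((\log q)^2)$ operations, and a rounding error is multiplied by $O(q)$ in the later ones. Hence $O(\log q)$ binary places suffice to obtain a pair $(\fb,u)\sim(\fa,t+\theta_0)$ with $|\theta_0|\le1$.

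The required labels are labels of $(\fb,u+\theta)$ with $|\theta|\le2$. The norms $\|\cdot\|_{u+\theta}$ and $\|\cdot\|_u$ differ by a factor of at most $e^2$. So each such label is $\alpha^{-1}\fb$, where $\|\alpha\|_u$ is at most $e^4$ times the minimum of $\|\cdot\|_u$ on $\fb\setminus\{0\}$. The coordinates of such an $\alpha$ in a reduced basis are bounded by an absolute constant. We let $\Phi(\xi)$ consist of the ideals $\alpha^{-1}\fb$ for all nonzero $\alpha$ whose coordinates obey this bound.
\end{proof}

The lemma has two immediate consequences.
\begin{enumerate}
\item[(P1)] If $\Phi(\xi_1)$ meets $\Phi(\xi_2)$, then the ideals of $\xi_1$ and $\xi_2$ lie in the same class.
\item[(P2)] If $\xi_2\sim\xi_1(\OO,\theta)$ with $|\theta|\le1$, then $\Phi(\xi_1)$ meets $\Phi(\xi_2)$.
\end{enumerate}

We describe a subgroup $G\subseteq\Cl$ by ideals $\fg_1,\dots,\fg_s$ of the form $\fa_n$, $n\in\mathcal S$, whose classes generate $G$, together with the order $k_i\ge2$ of each $[\fg_i]$ modulo $\langle[\fg_1],\dots,[\fg_{i-1}]\rangle$. Thus $|G|=k_1\cdots k_s$ and $s=O(\log q)$.

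\begin{lemma}\label{lem:search}
Let $G$ be given in this way, and put $V=\rho|G|$.

\textup{(1)} Given $N$ ideals of the form $\fa_n^j$, with $n\in\mathcal S$ and $N,j=O(q)$, one can decide which of them have their classes in $G$ in total time $\Ot(N+\sqrt{NV})$.

\textup{(2)} Given $n\in\mathcal S$, one can find the order of $[\fa_n]$ modulo $G$ in time $\Ot(q^{1/4})$.

Both algorithms are deterministic.
\end{lemma}

\begin{proof}
Put $k_0=\rho$, and consider the following family of $V$ pairs:
\[
W=\big\{(\fg_1^{e_1}\cdots\fg_s^{e_s},e_0):\ e_i\in\Z,\ 0\le e_i<k_i\ (0\le i\le s)\big\}.
\]
The second coordinate of a pair can be reduced modulo $R\le\rho$. It follows that
\begin{equation}\label{eq:cover}
[\fa]\in G\iff(\fa,0)\sim w(\OO,\theta)\text{ for some }w\in W,\ 0\le\theta<1.
\end{equation}

(1) Let $T=\min\{V,\lceil\sqrt{NV}\rceil\}$. Let $i\le s$ be the largest index with $P=k_0\cdots k_{i-1}\le T$, and put $b=\min\{k_i,\lfloor T/P\rfloor\}$. Let $W_1$ consist of the members of $W$ with $e_i<b$ and $e_{i+1}=\dots=e_s=0$. Let $W_2$ consist of those with $e_0=\dots=e_{i-1}=0$ and $b\mid e_i$. Then
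\[
W\subseteq W_1W_2,\qquad T/2\le|W_1|=Pb\le T,\qquad|W_1||W_2|\le2V.
\]
By \eqref{eq:cover}, (P1) and (P2), we have $[\fa]\in G$ if and only if $\Phi((\fa,0)w_2^{-1})$ meets $\Phi(w_1)$ for some $w_1\in W_1$ and $w_2\in W_2$. Store the union of the sets $\Phi(w_1)$ in one table. Each of the $N$ ideals then needs $O(V/T)$ lookups. The total time is $\Ot(T+NV/T)=\Ot(N+\sqrt{NV})$.

(2) Write $\fa=\fa_n$. By \eqref{eq:U} we can choose an integer $U\ge\rho h$ with $U\ll\sqrt q\log q$. The required order is at most $Z=\lfloor U/V\rfloor$. If $V\ge\sqrt U$, apply (1) to $\fa,\fa^2,\dots,\fa^Z$. This takes time $\Ot(\sqrt U)$.

If $V<\sqrt U$, put $c=\lceil\sqrt U/V\rceil$. Store the sets $\Phi(w(\fa,0)^j)$ for $w\in W$ and $0\le j<c$, recording with each ideal the largest $j$ for which it occurs. The table has $O(\sqrt U)$ entries. By \eqref{eq:cover}, (P1) and (P2), the set $\Phi((\fa,0)^{cm})$ meets $\Phi(w(\fa,0)^j)$ for some $w\in W$ exactly when $[\fa]^{cm-j}\in G$. Try $m=1,2,\dots$ until there is a match, and take the largest matching $j$. Then $cm-j$ is the required order. At most $\lceil Z/c\rceil\le\sqrt U+1$ values of $m$ are tried.
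\end{proof}

\subsection{The main theorems}

\begin{theorem}\label{mainI}
For every $\varepsilon>0$ there is a deterministic algorithm which, given a fundamental discriminant $D<0$, computes $h(D)$ in time $O_\varepsilon(|D|^{1/4+\varepsilon})$.
\end{theorem}

\begin{proof}
Fix an integer $r\ge2$ with $1/r<\varepsilon$, and put $\eta=1/(8r^2)$. Let
\[
x=\lceil q^{1/4+1/r}\rceil,\qquad M=\lceil q^{1/2-3\eta}\rceil,\qquad
h_0=\frac{\sqrt q}{\pi}\sum_{n\le x}\frac{\chi(n)}n.
\]
In Lemma \ref{lem:burgess} we have $(Q/x)^{1/r}\le q^{-1/(2r^2)}=q^{-4\eta}$. So \eqref{eq:cnfI} and \eqref{eq:LB} give $h-h_0\ll q^{1/2-4\eta}$. Choose $q_0>8$ such that, for $q\ge q_0$, Proposition \ref{prop:large} applies and
\begin{equation}\label{eq:close}
|h-h_0|+1<M/2.
\end{equation}
The algorithm is as follows.
\begin{enumerate}
\item Compute $\mathcal S$ and the ideals $\fa_n$, $n\in\mathcal S$. If $q<q_0$ or $|\mathcal S|<q^{1/4}$, compute $h$ by counting reduced forms, and stop.
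\item Choose an integer $U\ll\sqrt q\log q$ that exceeds the right side of \eqref{eq:U}. Apply Proposition \ref{prop:divisor} to the group $G$ generated by the classes $[\fa_n]$, $n\in\mathcal S$, with the bounds $M$ and $U$. Let $d$ be the result.
\item Compute $h_0$ with error at most $1$, and return the multiple of $d$ nearest to this approximation.
\end{enumerate}

Suppose that the algorithm passes the first step. Then Proposition \ref{prop:large}, with $\rho=1$ and $\mathcal A=\mathcal S$, gives $|G|\ge M$. Also $|G|\le h\le U$, so Proposition \ref{prop:divisor} applies. It yields $d\ge M$, and $d$ divides $|G|$ and hence $h$. By \eqref{eq:close}, the approximation in the third step is at distance less than $d/2$ from $h$. The output is therefore $h$.

By Lemma \ref{lem:many}, the algorithm stops in the first step for only finitely many $D$, and these affect only the implied constant. For all other $D$, the three steps take time $\Ot(B)$, $\Ot(B+\sqrt U)$ and $\Ot(x)$, by Lemma \ref{lem:list} and Proposition \ref{prop:divisor}. In the third step it is enough to compute each term to $O(\log q)$ binary places. The total is $\Ot(q^{1/4+1/r})$, which is $O(q^{1/4+\varepsilon})$.
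\end{proof}

\begin{theorem}\label{mainR}
Let $\varepsilon>0$.

\textup{(1)} There is a deterministic algorithm which, given a fundamental discriminant $D>0$, computes $h(D)$ in time $O_\varepsilon(D^{4/11+\varepsilon})$.

\textup{(2)} There is a randomized algorithm for the same task whose output is always correct and whose expected time is $O_\varepsilon(D^{1/4+\varepsilon})$.
\end{theorem}

\begin{proof}
In both parts we begin by computing $R$, $\rho$, $\mathcal S$ and the ideals $\fa_n$, with $\eta$ as specified below. If $q$ is below a suitable fixed bound, or if $|\mathcal S|<q^{1/4}$, we compute $h$ by the classical method. By Lemma \ref{lem:many} this concerns only finitely many $D$. From now on $q$ is large and \eqref{eq:many} holds.

(1) Fix a rational $\eta$ with $0<\eta<\min\{\varepsilon,1/300\}$, and set
\[
V_0=q^{16/33},\qquad N=\lceil q^{8/33+2\eta}\rceil.
\]
Then $N\le q^{1/4}$. Let $\mathcal A$ consist of the $N$ smallest members of $\mathcal S$.

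Start with $G=\{1\}$. As long as $\rho|G|<V_0$, we have $\rho|G|<N^2q^{-3\eta}$, so Proposition \ref{prop:large} shows that $[\fa_n]\notin G$ for some $n\in\mathcal A$. Find such an $n$ by Lemma \ref{lem:search}(1), compute the order of $[\fa_n]$ modulo $G$ by Lemma \ref{lem:search}(2), and adjoin this class to $G$. One round takes time
\[
\Ot\big(N+\sqrt{NV_0}+q^{1/4}\big)=\Ot\big(q^{4/11+\eta}\big)
\]
and at least doubles $|G|$. After $O(\log q)$ rounds, possibly none, we know the order of a subgroup $G$ with $R|G|\ge\rho|G|/6\ge V_0/6$.

By \eqref{eq:cnfR}, the number
\begin{equation}\label{eq:index}
\frac h{|G|}=\frac{\sqrt q\,L(1,\chi)}{2R|G|}
\end{equation}
is an integer. Use Lemma \ref{lem:weyl} with $x=\lceil q^{4/11+\eta}\rceil$ and $\delta=\eta/4$. In time $\Ot(x)$ it gives $L(1,\chi)$ with error $O(q^{-1/66-\eta/4})$. The resulting error in \eqref{eq:index} is
\[
\ll q^{1/2-1/66-\eta/4}V_0^{-1}=q^{-\eta/4}.
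\]
The error caused by the approximation of $R$ is $O(q^{-1})$. For large $q$, rounding to the nearest integer therefore gives $h/|G|$, and hence $h$.

(2) Take $r$ and $\eta$ as in the proof of Theorem \ref{mainI}, and now let $V_0=\frac14q^{1/2-3\eta}$. As long as $\rho|G|<V_0$, Proposition \ref{prop:large} and \eqref{eq:many} show that fewer than half of the $n\in\mathcal S$ have $[\fa_n]\in G$. Choose $n\in\mathcal S$ at random, apply Lemma \ref{lem:search}(2), and adjoin $[\fa_n]$ to $G$ if it is not already there. Each trial takes time $\Ot(q^{1/4})$, and with probability at least $1/2$ it at least doubles $|G|$. So we reach $\rho|G|\ge V_0$ after an expected $O(\log q)$ trials. Finally, \eqref{eq:LB} with $x=\lceil q^{1/4+1/r}\rceil$ gives the integer \eqref{eq:index} with error $O(q^{-\eta})$. This bound does not depend on the random choices.
\end{proof}

\begin{remark}\label{rem:effective}
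The algorithms verify \eqref{eq:many} directly, so Siegel's theorem is used only to bound their running times. The number $q_0$ in the proof of Theorem \ref{mainI} depends only on the constants in Burgess's theorem and in the divisor bound, and can be computed from $\varepsilon$. Moreover, by Tatuzawa's theorem \cite{Ta-51}, the hypothesis $L(1,\chi)\ge q^{-\delta/2}$ of Lemma \ref{lem:many} holds for all $q$ beyond an effective bound, with at most one exceptional $D$. Thus, for each $\varepsilon$, that algorithm resorts to counting reduced forms for at most one discriminant beyond an effective bound.
\end{remark}

\section{An example and applications}\label{sec:examples}

\subsection{An example}
We illustrate the last step in the proof of Proposition \ref{prop:divisor} with $D=-4027$, although this discriminant is far too small for the asymptotic estimates to be useful. The primes $13$ and $17$ split. Let $G=\langle[\fa_{13}],[\fa_{17}]\rangle$. The identities
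\[
4\cdot13^3=69^2+4027,\qquad4\cdot17^3=125^2+4027
\]
show that $\fa_{13}^3$ and $\fa_{17}^3$ are principal, so $|G|$ is a power of $3$. The group $G$ contains the classes of the five reduced forms
\[
(1,1,1007),\qquad(13,\pm9,79),\qquad(17,\pm11,61).
\]
With $M=5$ we obtain $d=9$. Thus $9\mid h$, and we did not have to list $G$. Any approximation to $h$ with error less than $9/2$ now determines $h$, which is in fact $9$.

\subsection{Hurwitz class numbers and sums of three squares}
The Hurwitz class numbers $H(n)$ are the coefficients of Zagier's mock modular form of weight $3/2$ \cite{Za-75}. For $n\equiv1,2\pmod4$ one has $H(n)=0$. If $-n=Df^2$ with $D<0$ fundamental, then
\begin{equation}\label{eq:hurwitz}
H(n)=\frac{2h(D)}{|\OO^\times|}\sum_{k\mid f}\mu(k)\chi(k)\sigma(f/k),
\end{equation}
where $\mu$ is the M\"obius function and $\sigma$ is the sum of divisors. By Gauss's theorem, the number $r_3(n)$ of integer solutions of $x^2+y^2+z^2=n$ is
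\begin{equation}\label{eq:r3}
r_3(n)=12\big(H(4n)-2H(n)\big).
\end{equation}

\begin{cor}
For every $\varepsilon>0$, the numbers $H(n)$ and $r_3(n)$ can be computed from $n\ge1$ deterministically and unconditionally in time $O_\varepsilon(n^{1/4+\varepsilon})$. If $-n$ is a discriminant, the same holds for the class number of the order of discriminant $-n$.
\end{cor}

\begin{proof}
The Pollard--Strassen algorithm \cite{St-76} factors $n$ deterministically in time $O_\varepsilon(n^{1/4+\varepsilon})$. This gives $D$ and $f$, both for $n$ and for $4n$. Now apply Theorem \ref{mainI}, \eqref{eq:hurwitz} and \eqref{eq:r3}. For the order $\OO_f$ of conductor $f$, use the classical formula
\[
h(Df^2)=\frac{f\,h(D)}{[\OO^\times:\OO_f^\times]}\prod_{p\mid f}\Big(1-\frac{\chi(p)}p\Big).\qedhere
\]
\end{proof}

\end{document}
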